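\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmIntr}{Theorem}
\renewcommand{\thethmIntr}{\Alph{thmIntr}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb P}\newcommand{\bQ}{\mathbb Q}\newcommand{\bC}{\mathbb C}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\tC}{{\widetilde C}}\newcommand{\sm}{{\rm sm}}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Pic}{Pic}
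\DeclareMathOperator{\Sing}{Sing}\DeclareMathOperator{\Cliff}{Cliff}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\pd}{pd}\DeclareMathOperator{\ord}{ord}

\title[Prym semicanonical pencils and a Torelli theorem]{The Prym map on semicanonical pencils and a Torelli theorem from genus seven on}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lahoz, Naranjo and Rojas proved that for $g\ge6$ the Prym map is generically finite on the divisors $\cT^e_g,\cT^o_g\subset\cR_g$ of Prym semicanonical pencils, and asked for its degree. We show that both degrees are $1$ for every $g\ge7$. More generally, we prove that every \'etale double cover of a curve of Clifford index at least $3$ is determined by its Prym variety, with no restriction on the genus. The hardest cases are $g=7$ and $g=8$.
\end{abstract}

\maketitle

\section{Introduction}

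Let $\cR_g$ be the moduli space of pairs $(C,\eta)$, where $C$ is a smooth complex curve of genus $g$ and $\eta\in JC$ has order $2$, and let $\cP_g:\cR_g\to\cA_{g-1}$ be the Prym map. A \emph{semicanonical pencil} on $C$ is an even, effective theta-characteristic $L$. The pairs for which $C$ has one form two irreducible divisors $\cT^e_g$ and $\cT^o_g$, distinguished by the parity of $h^0(L\otimes\eta)$.

Lahoz, Naranjo and Rojas studied $\cP_g$ on these divisors in \cite[Theorems A and B]{LNR}. For $g\ge6$ they proved that both restrictions are generically finite, and that $\deg(\cP_6|_{\cT^e_6})=27$. They asked for the degree on $\cT^o_g$. Together with Spelta, they later showed that it is $1$ for $g=6$ \cite{LNRS}. Our first result gives all the remaining degrees.

\begin{thmIntr}\label{mainA}
Let $g\ge7$.
\begin{enumerate}[\rm(1)]
\item The maps $\cP_g|_{\cT^e_g}$ and $\cP_g|_{\cT^o_g}$ are birational onto their images.
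\item The same holds for every irreducible divisor of $\cR_g$, other than the divisor of covers of tetragonal curves in $\cR_7$.
\end{enumerate}
\end{thmIntr}

The generic Torelli theorem of Friedman--Smith and Kanev \cite{FS,Ka} gives no information on a prescribed divisor. Moreover $\cP_g$ is never injective, by Donagi's tetragonal construction \cite{Do}. Donagi conjectured that injectivity holds away from tetragonal curves, and Verra found that plane sextics must be excluded too \cite{Ve}. These exceptions are the curves of Clifford index at most $2$. We deduce Theorem~\ref{mainA} from the corrected conjecture (see \cite{LS} and the introduction of \cite{IL}), which we prove in its whole range.

\begin{thmIntr}\label{mainB}
If $(C,\eta)\in\cR_g$ and $\Cliff(C)\ge3$, then $(C,\eta)$ is the only point in its fiber of $\cP_g$.
\end{thmIntr}

The hypothesis forces $g\ge7$, and the bound $3$ is optimal by \cite{Do,Ve}. Theorem~\ref{mainB} contradicts the counterexamples claimed by Izadi and Lange \cite{IL}. In Remark~\ref{IL} we show that a step of their proof is false. We do not treat the second question of \cite{LNR}, the intrinsic description of $\cP_6(\cT^o_6)$.

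The starting point is an idea of Welters \cite{We2}, who recovered a general cover of large genus from the translates of the theta divisor $\Xi$ that contain $\Sing\Xi$. See also \cite{De1}, and \cite{LN} for a related use of theta-duality. We show that the \emph{scheme} $V^3$ of stable singularities determines the cover, and that this scheme is determined by one class $\bar v\in H^4(\Xi_\sm,\bQ)$. It remains to prove that a second cover cannot produce a new class. This is a question on the homology of the variety $X$ of effective divisors lying over $\Xi$, studied in \cite{Be,SV1}.

For $g\ge9$ the singularities of $X$ are small enough for a short Lefschetz argument. For $g=7,8$ they are not, because the exceptional singularities of $\Xi$ can have the same dimension as the stable ones. This already happens at the general point of $\cT^e_7$. In genus $8$ we compute the relevant homology from $W^1_6(C)$. In genus $7$ we show that a new class would satisfy two incompatible inequalities.

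\medskip
\textbf{Structure of the paper.} Section~\ref{prelim} collects the facts we need on $X$ and on pencils of low degree. In Section~\ref{recover} we recover the cover from $\bar v$. Sections~\ref{g8} and~\ref{g7} prove Theorem~\ref{mainB} for $g\ge8$ and for $g=7$, and Section~\ref{div} deduces Theorem~\ref{mainA}.

\section{Preliminaries}\label{prelim}

We work over $\bC$ and put $n=g-1\ge6$. Line bundles on curves are written additively, $K$ is the canonical bundle of $C$, and $\theta$ is the theta class on $\Pic^dC$. Homology is Borel--Moore homology with rational coefficients. On smooth varieties we identify it with cohomology. Projective bundles parametrize lines.

\subsection{The Pfaffian structure and the divisor variety}\label{pfaff}
Let $f:\tC\to C$ be the cover defined by $\eta$, with involution $\sigma$ and Prym variety $P$. We use the $P$-torsor
\[
P^+=\{M\in\Pic^{2n}\tC\mid \Nm M=K,\ h^0(M)\text{ even}\}
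\]
and its theta divisor $\Xi=\{h^0\ge2\}$, of class $\xi$. Choose a Poincar\'e bundle $\cL$ on $\tC\times P^+$ with $\cL\otimes\sigma^*\cL\cong\omega_\tC$. Let $R$ be its derived direct image on $P^+$, and put $\cF=\cH^1(R)$.

We recall the following from \cite{Mu,DP,SV2}. Near a point $M$ with $h^0(M)=m$, the complex $R$ is given by a skew-symmetric $m\times m$ matrix $\phi$ vanishing at $M$, and $\Pf\phi$ is an equation of $\Xi$. The differential of $\phi$ at $M$ is dual to the Prym--Petri map
\[
\mu_M:\textstyle\bigwedge^2H^0(M)\to H^0(K+\eta),\qquad s\wedge t\mapsto s\,\sigma^*t-t\,\sigma^*s .
\]
The Pfaffians of size $m-2$ define the scheme $Z=V^3(C,\eta)$, supported on $\{h^0\ge4\}\subset\Sing\Xi$. It is the preimage of a Schubert variety of codimension $6$ in a bundle of isotropic Grassmannians, and its expected class is $\xi^6/45$. On $\Xi\setminus Z$ the sheaf $\cF$ is a vector bundle of rank $2$ with determinant $\cO(\Xi)$.

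Let $\widehat X\subset\tC^{(2n)}$ be the preimage of $|K|=\bP^n$, and let $\pi:X\to\Xi$ be its half lying over $P^+$. The fiber of $\pi$ over $M$ is $|M|$, and locally $X$ is the scheme of lines killed by $\phi$. So $X$ is singular at ${\rm div}(s)$ exactly when $\mu_M(s\wedge t)=0$ for some $t\notin\bC s$. In that case $s/t$ is a function on $C$. Hence $\Sing X$ lies over
\[
\cB=\{2E+F\in|K|\ \mid\ E,F\ge0,\ h^0(E)\ge2\}.
\]

Let $h\in H^2(\widehat X)$ be the class of the divisors containing a given point. The hyperplane class of $|K|$ pulls back to $H=2h$. Beauville's formula \cite[Th\'eor\`eme 1]{Be}, which is invariant under deformation, gives $\pi_*h^j=2^{j-1}\xi^j/j!$ in $H^*(P^+)$ for $j\ge1$. For $u\in H_{2n-4}(X)$ put
\[
w_j(u)=\pi_*(h^ju)\in H^{2j+4}(P^+).
\]
The class $v=h^2-\xi h+\xi^2/3$ then satisfies
\begin{equation}\label{wv}
w_0(v)=w_1(v)=w_2(v)=0,\qquad w_3(v)=\xi^5/45,\qquad w_4(v)=\xi^6/45 .
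\end{equation}
We call $\alpha+h\beta+ch^2$ \emph{tautological} if $\alpha\in H^4(P)$, $\beta\in H^2(P)$ and $c\in\bQ$. By hard Lefschetz, $w_0=w_1=0$ forces $\beta=-c\xi$ and $\alpha=c\xi^2/3$, so the class is $cv$. Together with \eqref{wv}, this also shows that the tautological classes form a space of dimension $b_4(P)+b_2(P)+1$.

Over $\Xi_\sm$ we have $X=\bP(\cF^\vee)$, so there $v$ is the pullback of
\[
\bar v=\xi^2/3-c_2(\cF)\in H^4(\Xi_\sm).
\]
This class is algebraic and invariant under the symmetry $\sigma^*$ of $\Xi$. Suppose that $\dim\Sing\Xi\le n-6$. Then $H^j(P^+)$ injects into $H^j(P^+\setminus\Sing\Xi)$ for $j\le10$. So \eqref{wv} shows that \emph{$\bar v$ is nonzero and has zero direct image in $H^6(P^+)$}.

\subsection{A decomposition of the homology of $X$}\label{types}
Order the points $z_1,\dots,z_{2n}$ of a divisor in $\widehat X$. The group $\langle\sigma\rangle^{2n}$ acts on the resulting cover of $\widehat X$, and its characters are indexed by the subsets $I\subset\{1,\dots,2n\}$. Grouping them by $k=|I|$ gives a decomposition into \emph{types}
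\[
H_*(\widehat X)=\bigoplus_{k=0}^{2n}H_*(Y_k,\eta),\qquad Y_k=\{(E,E')\in C^{(k)}\times C^{(2n-k)}\mid E+E'\in|K|\}.
\]
Here $\eta$ also denotes the corresponding rank one local system on $\Pic^kC$ and its pullbacks. The same decomposition holds in cohomology, and over locally closed subsets of $|K|$. We write $y_k$ for the component of type $k$ of a class $y$. The components of an algebraic class are algebraic, $\sigma$ acts on type $k$ by $(-1)^k$, and
\begin{equation}\label{orth}
\int_{\widehat X}yy'=2^{2n}\sum_k\int_{Y_k}y_ky'_k .
\end{equation}
The variety $Y_k$ is smooth at $(E,E')$ unless $h^0(\gcd(E,E'))\ge2$. In particular it is smooth over $|K|\setminus\cB$.

Replacing one $z_i$ by $\sigma z_i$ changes the parity of $h^0$ \cite{Mu}. So the function equal to $1$ on $X$ and to $-1$ on $\widehat X\setminus X$ has type $2n$, and multiplication by it exchanges the types $k$ and $2n-k$. Thus $H_*(X)$ splits into types $0\le k\le n$, and for $k<n$ the summand is $H_*(Y_k,\eta)$.

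The class $h$ has type $0$. A class $\beta\in H^1(P)=H^1(C,\eta)$ pulls back to $\sum_i\beta(z_i)$, which has type $1$. By the K\"unneth formula,
\begin{equation}\label{kunneth}
H^j(C^{(k)},\eta)=0\quad(j\ne k),\qquad H^k(C^{(k)},\eta)=H^k(P).
\end{equation}
Let $\rho:Y_k\to C^{(k)}$ be the projection. A class $\mu\in H^k(P)$ has components of types $k,k-2,\dots$, and $\mu_k=\rho^*\mu$. For $k\le n$, the map $\rho$ is a $\bP^{n-k}$-bundle away from $C^1_k=\{h^0(E)\ge2\}$. We put $G_k=\rho^{-1}(C^1_k)$.

\medskip
\emph{From now on we assume $\Cliff(C)\ge3$.} In particular $C$ has no $g^1_4$ and no $g^2_6$, and $K+\eta$ is very ample. For $k\le4$ we have $G_k=\emptyset$, so \eqref{kunneth} and a count of dimensions give:

\begin{lem}\label{taut}
The sum of the types $0,2,4$ in $H_{2n-4}(X)$ is the space of tautological classes.
\end{lem}

\subsection{Pencils of degree five and six}
The dimension bounds below are of the kind obtained by Keem, Coppens and others (see \cite{Ke,BKMO}). We include proofs. Standard facts on $W^r_d$ are taken from \cite{ACGH}.

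For $d=5,6$, let $\cN$ be a Poincar\'e bundle normalized at a point $z\in C$. Let $A$ be the rank $2$ bundle of its sections on $W^1_d$, and $a=c_1(A^\vee)$. The base points of the pencils are the zeros of a section of $A^\vee\otimes\cN$ on $C\times W^1_d$, and
\begin{equation}\label{base}
{\rm pr}_*\,c_2(A^\vee\otimes\cN)=d\,a-2\theta .
\end{equation}

\begin{lem}\label{BN}
\begin{enumerate}[\rm(1)]
\item If $g\ge8$, then $W^1_5$ is finite.
\item If $g=8$, every component of $W^1_6$ is a surface. It contains a curve $L+C$ with $L\in W^1_5$, whose general point is smooth on $W^1_6$. If $g\ge9$, then $\dim W^1_6\le1$.
\item If $g=7$, then $W^1_5$ is a reduced curve, and $W^1_6$ is an irreducible threefold whose singularities are isolated and of type $A_j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Every $L\in W^1_5$ is a base-point-free pencil. Suppose first that $C$ has a $g^2_7$, say $N$. The base-point-free pencil trick gives $h^0(N-L)+h^0(N+L)\ge6$. If $N-L$ is not effective, then $h^0(K-N-L)\ge g-7$, and the Clifford index forces $g=8$. In that case $K-N$ is a $g^2_7$ too. So $L$ is the projection from a singular point of one of at most two plane septics, and there are finitely many such $L$.

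Suppose now that $C$ has no $g^2_7$ and that $B\subset W^1_5$ is an irreducible curve. Let $L_1,L_2\in B$, possibly equal. By semicontinuity and the Clifford index, $h^0(L_1+L_2)=4$. This series maps $C$ birationally onto a curve in the smooth locus of an irreducible quadric. The curve has no point of multiplicity $\ge3$, so a line cutting a divisor of degree $5$ on it lies in the quadric. Hence, for $L_3\in B\setminus\{L_1,L_2\}$, the class $L_1+L_2-L_3$ is not effective, and
\begin{equation}\label{mult}
H^0(L_1+L_2)\otimes H^0(L_3)\to H^0(L_1+L_2+L_3)
\end{equation}
is injective. Thus $h^0(K-L_1-L_2-L_3)\ge g-8$. For $g\ge10$ this contradicts $\Cliff(C)\ge3$. For $g=9$ it gives $K-B-B-B\subset W_1$. Then $-B$ is a translate of $C$ and $B+B$ is a surface, which is absurd.

Let $g=8$. Since $h^0(K-2L)=1$ on $B$, the scheme $W^1_5$ is smooth along $B$. Fix $L_1\ne L_2$ and let $L_3$ vary. By \eqref{base} we have $5a=2\theta$ on $B$, so the determinant of \eqref{mult} has degree $(4a-\theta)\cdot B=\frac35\theta\cdot B$. It vanishes only at $L_1$ and $L_2$. At $L_1$ the kernel is $H^0(L_2)$, and the tangent direction of $B$ is the coboundary of a section $t\in H^0(2L_1)\setminus\Sym^2H^0(L_1)$. An element $s$ of the kernel survives to first order only if
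\[
st\in H^0(L_1)\cdot H^0(L_1+L_2)=\Sym^2H^0(L_1)\cdot H^0(L_2).
\]
The injectivity of \eqref{mult} for $(L_1,L_1,L_2)$ then gives $s=0$. So both zeros have order $2$, and $\frac35\theta\cdot B=4$. This is impossible.

(2) Let $S$ be a component of dimension $\ge2$. The bundle $A^\vee$ is ample, so its section given by evaluation at $z$ vanishes somewhere on $S$, as in \cite{FHL}. This holds for every $z$, so by (1) $S$ contains a curve $L+C$. For general $z$, the tangent space to $W^1_6$ at $L+z$ has dimension $10-g+h^0(K-2L-z)$. This is at most $2$, because $h^0(2L)\le4$. Hence $W^1_6$ is a smooth surface there, and $h^0(K-2L-z)=g-8$. For $g=8$ all components have dimension $\ge2$, and we are done.

For $g\ge9$ the Petri map at $L+z$ has a kernel element $s_1\otimes t_2-s_2\otimes t_1$ with $(t_1,t_2)$ nonzero at $z$. The Petri map has locally constant rank, so this element deforms along $S$. Near $z$, the deformed pair $(s_1,s_2)$ is a multiple of $(t_1,t_2)$, so it keeps a base point. Thus $S\subset W^1_5+C$, contradicting (1).

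(3) By the pencil trick all Petri kernels have dimension $\le1$, so the singularities are hypersurface singularities. The kernel of the Hessian consists of the tangent vectors along which the Petri kernel deforms. We check that it has dimension $\le1$.

A point $L\in W^1_5$ is singular when $K-2L$ has an effective divisor $D=x+y$. If the kernel deforms, so does $D$, and $2\dot L+\dot D=0$. The plane $H^0(K-D)^\perp$ is not contained in $T_LW^1_5$, since otherwise $D$ would be fixed in the net $|K-L|=|L+D|$. So at most one direction occurs, and the local equations of $W^1_5$ are $t_1^2=t_2^j$ or $t_1^2=0$. A nonreduced component would therefore be double and disjoint from the others. As $W^1_5$ is connected \cite{FL}, this contradicts $\theta\cdot W^1_5=35$.

A singular point $N\in W^1_6$ is either a base-point-free theta-characteristic or of the form $L+x$, with $K-N=L+y$ as above. There are finitely many of these. Consider a first-order deformation of the relation $s_1t_2=s_2t_1$, where $s_i\in H^0(N)$ and $t_i\in H^0(K-N)$. In the first case it gives $2\dot N=0$. If $x\ne y$, one of the two pairs is nonzero at each point of $C$. The deformation then comes from one of $(L,x,y)$, and we have just bounded those. If $x=y$, the ratio $t_i/s_i$ acquires at most a simple pole at $x$, so $\dot N$ lies in the line $H^0(K-x)^\perp$. Finally $W^1_6$ is connected and normal, hence irreducible.
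\end{proof}

\subsection{Singularities of $X$ and of $\Xi$}

\begin{lem}\label{sing}
\begin{enumerate}[\rm(1)]
\item We have $\dim\cB\le n-5$, and $\dim\cB\le n-6$ if $g\ge9$. Moreover $\dim(\Sing\Xi\setminus Z)\le n-6$.
\item Let $M$ be a general point of an irreducible $W\subset Z$ with $\dim W\ge n-6$. Then $h^0(M)=4$, $\mu_M$ has rank $\ge4$, and $\bP(\ker\mu_M)$ contains only finitely many decomposable elements.
\item If moreover $\dim W\ge n-5$, then $\mu_M$ has rank $5$, $Z$ is smooth of dimension $n-5$ at $M$, and $X$ is smooth along $|M|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider a family of divisors $2E+F\in|K|$ in which $|E|$ is a complete base-point-free $g^r_d$. The derivative of the corresponding differential vanishes on $E$, so the family has codimension $\ge d-r$ in $|K|$. As $d\ge2r+3$, only $(d,r)=(5,1),(6,1),(7,2)$ need attention.

For $g\le8$ only $(5,1)$ matters. By Lemma~\ref{BN} there are finitely many such pencils, and $h^0(K-2E)=1$, so the family has dimension $\le1$. For $g\ge9$, Lemma~\ref{BN} and the inclusion $W^2_7-C\subset W^1_6$ show that $E$ depends on at most $d-r-3\le2$ parameters. This suffices if $F$ does not move. If $F$ moves, its Clifford index is even, hence $\ge4$, and $\dim|F|\le g-3-d$. The total is then at most $g-6-r\le n-6$.

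The nonempty fibers of $\Sing X\to\Xi$ are unions of lines, and $\Sing\Xi\setminus Z\subset\pi(\Sing X)$. This gives the last assertion.

(2), (3) Each decomposable element of $\bP(\ker\mu_M)$ gives a line in $|M|\cap\Sing X$. By (1) there are finitely many of them, and none if $\dim W\ge n-5$. The Grassmannian of pencils in $|M|$ has dimension $2m-4$, where $m=h^0(M)$. So $\mu_M$ has rank $\ge2m-4$, respectively $\ge2m-3$. Since $\phi$ vanishes on $W$ near $M$, this rank is at most $n-\dim W$. The assertions follow.
\end{proof}

\section{Recovering the cover from a cohomology class}\label{recover}

For $x\in\tC$ put $[x]=\cO(x-\sigma x)$, and let $\Sigma\subset P$ be the irreducible surface of sums $[x]+[y]$. The next proof is a global form of the resolution of J\'ozefiak and Pragacz \cite{JP}.

\begin{prop}\label{dual}
Suppose that $\dim\Sing\Xi\le n-6$. Then $Z$ is Cohen--Macaulay. The nonzero $p\in P$ such that $Z+p\subset\Xi$ as schemes lie in an irreducible variety of dimension $\le2$.
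\end{prop}

\begin{proof}
Write $R\otimes R=\Sym^2R\oplus\bigwedge^2R$. Both summands are locally complexes of free modules in degrees $0,1,2$, with $\cH^0=0$. The sheaf $\cH^1(R\otimes R)$ is locally the kernel of $\phi\otimes\cF$, so it is reflexive on the normal variety $\Xi$. It can therefore be computed off $Z$, where it is $\cF\otimes\cF(-\Xi)$. We obtain triangles
\[
\cO_\Xi[-1]\to\textstyle\bigwedge^2R\to\Sym^2\cF[-2],\qquad
(\Sym^2\cF)^{\vee\vee}(-\Xi)[-1]\to\Sym^2R\to\bigwedge^2\cF[-2].
\]
In each of them $\pd\cH^2\le\pd\cH^1+2$ over $\cO_{P^+}$. The first gives $\pd\Sym^2\cF\le3$. As $Z$ has codimension $6$, the sheaf $\Sym^2\cF$ is reflexive. The second then gives $\pd\bigwedge^2\cF\le5$, so $\bigwedge^2\cF$ is torsion-free on $\Xi$. Hence the surjection $\bigwedge^2\cF\to I_{Z/\Xi}(\Xi)$ defined by the submaximal Pfaffians is an isomorphism. In particular $\pd\cO_Z\le6$, and $Z$ is Cohen--Macaulay.

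Let $\alpha\in\Pic^0P^+$. We compute the cohomology of $R\otimes R$ and its twists on $\tC^2\times P^+$, projecting first to $\tC^2$. This shows that $R\otimes R(-\Xi)\otimes\alpha$ has no cohomology in degrees $<n$. Also $H^4(\cO_\Xi(-\Xi)\otimes\alpha)=0$, since $n\ge6$. By the first triangle $H^2(\Sym^2\cF(-\Xi)\otimes\alpha)=0$. By the second,
\[
H^2(\Sym^2R\otimes\alpha)\to H^0(I_{Z/\Xi}(\Xi)\otimes\alpha)
\]
is surjective. The source vanishes unless $\cL_x\otimes\cL_y\otimes\alpha$ is trivial for some $x,y\in\tC$. If $p\ne0$ and $Z+p\subset\Xi$, then the translate $\Xi-p$ gives a nonzero element of the target, for the $\alpha$ corresponding to $p$.
\end{proof}

The following lemma is a topological version of the residue formula for Chern characters of matrix factorizations; compare \cite{BvS,PV}.

\begin{lem}\label{period}
Let $\phi:(\bC^6,0)\to(\bigwedge^2\bC^4,0)$ be a germ such that $F=\Pf\phi$ has an isolated singularity, with link $\Lambda$. Then the class $c=c_2({\rm coker}\,\phi)\in H^4(\Lambda)$ is nonzero. The hypersurface $\{F=0\}$ and the line $\bQ c$ determine the ideal $I$ of the entries of $\phi$.
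\end{lem}

\begin{proof}
Let $\gamma$ be the $6$-cycle in $\{F\ne0\}$ obtained as the tube over the Poincar\'e dual of $c$. We claim that there is a constant $e\neq0$ such that, for every holomorphic germ $G$,
\[
\int_\gamma\frac{G\,dz}{F^3}=e\cdot{\rm Res}_0\begin{bmatrix}G\,dz\\ \phi_{12},\dots,\phi_{34}\end{bmatrix}.
\]
Suppose first that $\phi$ is the identity. Then $\Lambda$ is a circle bundle over $G(2,4)$ and $c$ generates $H^4(\Lambda)=\bQ$. So $\gamma$ pairs nontrivially with the generator $dz/F^3$ of $H^6(\{F\ne0\},\bC)$. By homogeneity only $G(0)$ contributes, which proves the claim in this case. In general $\phi$ is finite and $c$ is the pullback of the universal class, so $\gamma$ is the transfer of the universal cycle. The integral is therefore $e$ times the value at $0$ of the trace of $G\,dz$ under $\phi$. This value is the Grothendieck residue.

By local duality, $I$ is the set of $G$ such that $\int_\gamma GG'dz/F^3=0$ for all $G'$. This description is unchanged if $F$ is multiplied by a unit or $c$ by a nonzero scalar. As $1\notin I$, we have $c\ne0$.
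\end{proof}

Let $(C',\eta')\in\cR_g$ be any cover with the same Prym variety; nothing is assumed on $\Cliff(C')$. We identify the two pairs $(P^+,\Xi)$, and hence the two symmetries of $\Xi$. Primes denote the objects attached to $(C',\eta')$.

\begin{thm}\label{criterion}
If $\dim\Sing\Xi\le n-6$ and $\bar v'\in\bQ\bar v$, then $(C',\eta')\cong(C,\eta)$.
\end{thm}

\begin{proof}
By Section~\ref{pfaff} we have $\bar v'\ne0$. Let $M$ be a general point of a component of $Z$. By Lemma~\ref{sing}, $h^0(M)=4$ and $\mu_M$ has rank $\ge4$, so $M$ is a double point of $\Xi$. Take coordinates $(z,t)\in\bC^6\times\bC^{n-6}$ with $\Sing\Xi=\{z=0\}$. For a dense set of $t$, Lemma~\ref{period} applies to the corresponding slice. It shows that $\bar v$, and hence $\bar v'$, is nonzero on the link. So $\cF'$ is not locally free there. Since $\Xi$ has multiplicity $2$, the matrix $\phi'$ has size $4$. By Lemma~\ref{period} again, $Z$ and $Z'$ agree as schemes on these slices.

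Over the scheme $Z'$ near $M$, the sections of $\cL'$ form a bundle of rank $4$. For general $x,y\in\tC'$, those vanishing at $\sigma'x$ and $\sigma'y$ form a subbundle of rank $2$. Put $p=[x]+[y]$. The matrix $\phi'$ then has a nowhere zero kernel vector over $Z'+p$, so its Pfaffian vanishes there. Thus an equation of $\Xi-p$ vanishes on our slices of $Z$. Now $Z$ is Cohen--Macaulay, so it is flat over the $t$-space and has no embedded components. We conclude that $Z+p\subset\Xi$ for general $p\in\Sigma'$. The same argument applies to general $p\in\Sigma$. By Proposition~\ref{dual}, $\Sigma'=\Sigma$.

We finish as in \cite{We2}. The fiber over $0$ of the map $\tC^2\to\Sigma$, $(x,y)\mapsto[x]-[y]$, is the reduced diagonal. So the projectivized tangent cone of $\Sigma$ at $0$ is supported on $C$, embedded by $K+\eta$. The tangent cone of $\Sigma'$ contains the Prym-canonical image of $C'$. We get a nonconstant map $C'\to C$, which is an isomorphism because the genera agree. It pulls $K+\eta$ back to the moving part of $K'+\eta'$. Comparing degrees, it pulls $\eta$ back to $\eta'$.
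\end{proof}

\section{Genus at least 8}\label{g8}

\begin{prop}\label{alltaut}
If $g\ge8$, every $\sigma$-invariant class in $H_{2n-4}(X)$ is tautological.
\end{prop}

\begin{proof}
Let $g=8$. The invariant classes have types $0,2,4,6$, so by Lemma~\ref{taut} it suffices to prove $H_{10}(Y_6,\eta)=0$. Consider the exact sequence
\[
H_{10}(G_6,\eta)\to H_{10}(Y_6,\eta)\to H^4(Y_6\setminus G_6,\eta).
\]
The last group vanishes by \eqref{kunneth}, because $C^1_6$ has codimension $3$ in $C^{(6)}$. The variety $G_6$ is a $\bP^1\times\bP^2$-bundle over the surface $W^1_6$. So the first group has one generator for each component of $W^1_6$ on whose smooth locus $\eta$ is trivial. By Lemma~\ref{BN}(2) there is no such component, since $\eta$ is nontrivial on every nonempty Zariski-open subset of $L+C$.

Let $g\ge9$. By Lemma~\ref{sing}(1), the preimage in $X$ of a general $\bP^5\subset|K|$ is smooth and projective. By the Lefschetz theorem \cite[II.1.2]{GM}, its $H^4$ is $H^4(X_\sm)=H_{2n-4}(X)$. So the dimension of this space equals its value for a general Prym curve. It suffices to bound that value by $b_4(P)+b_2(P)+1$.

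For a general Prym curve all the $\mu_M$ are injective \cite{We1}, and $\Sing\Xi=Z$ is irreducible of dimension $n-6$ \cite{De2}. Thus $X$ is smooth, $\pi^{-1}(Z)$ has codimension $3$, and $H^4(X)=H^4(\Xi_\sm)\oplus H^2(\Xi_\sm)$. Cut $\Xi$ by $n-6$ general very ample divisors. We get a fivefold with nodes, whose links are $3$-connected with $b_4=1$. By Lefschetz, $H^2(\Xi_\sm)=H^2(P)$, and a class in $H^4(\Xi_\sm)$ that vanishes on all the links comes from $P$. As $Z$ is irreducible, vanishing on one link implies vanishing on all of them. This gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB} for $g\ge8$]
Suppose that $\dim Z>n-6$, and let $W$ be the union of the components of dimension $n-5$. Let $X_W\subset X$ be the closure of the $\bP^3$-bundle over a dense open subset of $W$ given by Lemma~\ref{sing}(3). Its class is $\sigma$-invariant, with $w_0=w_1=0$ and $w_3=[W]$. By Proposition~\ref{alltaut}, $[X_W]=cv$ for some $c$.

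Restrict this equality to a general fiber $\bP^3$, with universal quotient bundle $Q$. The skew forms killing a line form the bundle $\bigwedge^2Q^\vee$, and $d\phi$ has rank $5$. So the normal bundle of $X_W$ restricts to the kernel of a surjection $\bigwedge^2Q^\vee\to\cO$, and it has $c_2=2h^2$. Hence $c=2$, and \eqref{wv} gives
\[
[W]=\frac{16}{3}\cdot\frac{\xi^5}{5!}.
\]
This class is not integral, a contradiction. Therefore $\dim\Sing\Xi\le n-6$.

Now extend $\pi^*\bar v'$ to a $\sigma$-invariant algebraic class on $X$. It has $w_0=w_1=0$, because $\bar v'$ has zero direct image in $P^+$. So it is a multiple of $v$, and Theorem~\ref{criterion} applies.
\end{proof}

\section{Genus 7 and the threefold $W^1_6$}\label{g7}

In this section $n=6$, and Lemma~\ref{sing}(2) applies to every point of $Z$. Since $\dim\Sing X\le1$, a class $u\in H_8(X)=H^4(X_\sm)$ has a square in $H^8(X_\sm)=H_4(X)$. We will compare the numbers $u^2h^2$ and $u^2h\xi$.

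\subsection{Reduction to Picard number one}

\begin{lem}\label{NS}
If Theorem~\ref{mainB} fails in genus $7$, it fails for a Prym variety of Picard number $1$.
\end{lem}

\begin{proof}
Let $(C,\eta)$, $(C',\eta')$ be a counterexample. Map their $18$-dimensional Kuranishi spaces $U$, $U'$ to the $21$-dimensional Siegel space, so that the origins have the same image. The codifferential for $U$ is $\Sym^2H^0(K+\eta)\to H^0(2K)$, which is surjective because $\Cliff(C)\ge3$ \cite{GL,LS}. So $U$ is embedded, and its preimage in $U'$ has codimension $\le3$.

A N\'eron--Severi class not proportional to $\xi$ gives a nonscalar symmetric endomorphism. It splits $H^0(K'+\eta')=V_1\oplus V_2$, where $V_1$ is one eigenspace and $V_2$ is the sum of the others. Deformations preserving the class annihilate $V_1\cdot V_2\subset H^0(2K')$, which has dimension $\ge\dim V_1+\dim V_2-1=5$. So the Picard number exceeds $1$ only on countably many subsets of codimension $\ge5$ in $U'$. Choose a point of the preimage of $U$ outside them and near the origin. The two corresponding covers are still distinct, and the first curve is still not tetragonal.
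\end{proof}

\begin{lem}\label{split}
Suppose that $P$ has Picard number $1$. Let $u\in H_8(X)$ be algebraic and $\sigma$-invariant, with $w_0(u)=w_1(u)=w_2(u)=0$. Then $u=cv+u_6$ with $c\in\bQ$, and $w_j(u_6)=0$ for all $j$.
\end{lem}

\begin{proof}
By Lemma~\ref{taut}, $\tau=u-u_6$ is tautological. It is also algebraic, so $\tau=\alpha+b\,\xi h+ch^2$ with $b,c\in\bQ$. Classes of degree $\le4$ on $P$ have no component of type $6$, so $w_j(u_6)=0$ for $j\ge2$. Thus $w_2(\tau)=0$, which by hard Lefschetz means $\alpha=-\frac13(2b+c)\xi^2$. It follows that
\[
w_0(u_6)=-(b+c)\xi^2,\qquad w_1(u_6)=-\tfrac13(b+c)\xi^3 .
\]
Let $\beta_i,\beta_i'$ ($1\le i\le6$) be a symplectic basis of $H^1(C,\eta)$ for integration over $C$. Then
\begin{equation}\label{xi}
4\xi=\sum\beta_i\beta'_i .
\end{equation}
In a product of four distinct factors $\beta_i\beta'_i$, a term of type $6$ arises when the two members of one pair are evaluated at the same point. That pair contributes $H$. Hence $((4\xi)^4)_6=12H((4\xi)^3)_6$, that is, $(\xi^4)_6=6h(\xi^3)_6$. So $\xi^4w_0(u_6)=6\,\xi^3w_1(u_6)$, which forces $b+c=0$ and $\tau=cv$.
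\end{proof}

\subsection{Two inequalities}

\begin{prop}\label{lower}
Let $u\in H_8(X)$ be a nonzero algebraic class of type $6$ with $w_1(u)=0$. Then $u^2h^2>0$ and $u^2h^2\ge2\,u^2h\xi$.
\end{prop}

\begin{proof}
Put $T=W^1_6$. Let $A$, $B$ be the bundles on $T$ with fibers $H^0(N)$, $H^0(K-N)$. The classes $a=c_1(A^\vee)$ and $b=c_1(B^\vee)$ satisfy $a+b=\theta$. We have $C^1_6=\bP(A)$ and $G_6=\bP(A)\times_T\bP(B)$, with tautological lines $\ell,\ell'$ and $H=-c_1(\ell\otimes\ell')$. Locally $T$ is the zero scheme of a bilinear form $\psi$ on $A\times B$. The variety $C^{(6)}$ is defined by $\psi(\ell,\cdot)=0$, and $Y_6$ by $\psi(\ell,\cdot)=\psi(\cdot,\ell')=0$. So the normal bundles of $C^1_6\subset C^{(6)}$ and $G_6\subset Y_6$ are
\[
N_1=(A/\ell)^\vee\otimes B^\vee,\qquad N_2=(A/\ell)^\vee\otimes(B/\ell')^\vee .
\]
In particular $c_1(N_2)=\theta-H$. Integration along the fibers over $T$ gives
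\begin{equation}\label{push}
c_2(N_1)\mapsto-\theta,\qquad c_1(N_2)H\mapsto-2,\qquad c_1(N_2)H^2\mapsto-\theta .
\end{equation}

\emph{Step 1: $u$ comes from a divisor class on $T$.} The map $\rho$ is an isomorphism off $G_6$, and $H_8(C^{(6)},\eta)=0$. So $u\in H_8(Y_6,\eta)$ comes from $H_8(G_6,\eta)$. We have $H_6(T,\eta)=0$, because $T$ is irreducible with isolated singularities and contains the curves $L+C$. Hence $u$ is the preimage in $G_6$ of a class $S\in H_4(T,\eta)$. By \eqref{push}, $-2S$ is the direct image of $Hu|_{G_6}$, so $S$ is algebraic.

The link of a singular point of $T$ is a rational homology sphere, unless the equation is $t_1t_2=q_+q_-$ with $q_\pm=t_3\pm t_4^k$. In that case its $H_3$ is generated by the boundary of any of the smooth surfaces
\[
\Pi_\lambda=\{t_1=\lambda q_+,\ \lambda t_2=q_-\}.
\]
Two of these meet only at the origin, in a scheme of length $k$. Represent $S$ by two topological cycles $S_1,S_2$ that equal $m\Pi_{\lambda_1}$ and $m\Pi_{\lambda_2}$ near each such point, with $m\in\bQ$ and $\lambda_1,\lambda_2$ general. Elsewhere we take them in general position in $T_\sm$. They meet at these points and along a compact $2$-cycle $\zeta\subset T_\sm$ with untwisted coefficients. Put
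\[
s=-\theta\cdot\zeta,\qquad\delta=\sum km^2\ge0,
\]
where the sum runs over these singular points.

\emph{Step 2: the number $u^2h^2$.} Intersect the preimages of $S_1$ and $S_2$ in $Y_6$. Over $\zeta$ the excess bundle is $N_2$. Over a singular point they meet properly along $\bP^1\times\bP^1$, where $Y_6$ is generically smooth, with multiplicity $km^2$. By \eqref{push},
\[
\int_{Y_6}u^2H^2=s+2\delta .
\]
Next intersect their preimages in $C^{(6)}$. The cycle $\zeta$ contributes $s$, by \eqref{push}. The threefolds $\bP^1\times\Pi_{\lambda_i}$ meet along $\bP^1$ with multiplicity $k$. The excess bundle has degree $-2$, because the canonical class $\theta$ of $C^{(6)}$ is trivial on $\bP^1$. So the intersection number is $s-2\delta$. But both cycles represent $\rho_*(Hu)\in H^6(C^{(6)},\eta)$, which vanishes since $w_1(u)=0$. Therefore $s=2\delta$, and \eqref{orth} gives
\begin{equation}\label{h2}
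u^2h^2=2^{11}s\ge0 .
\end{equation}

Suppose that $s=0$. Restrict $S$ to a general surface section of $T$ of class proportional to $\theta$, and lift it to the double cover defined by $\eta$. We get an anti-invariant divisor class of square zero. It vanishes by the Hodge index theorem, so $S=0$ by Lefschetz. This contradicts $u\ne0$, and so $u^2h^2>0$.

\emph{Step 3: multiplication by $H^1(P)$.} For $\beta\in H^1(C,\eta)$, the class $\beta u$ has types $5$ and $7$. Its component $(\beta u)_5$ is the direct image in $Y_5$ of $\beta(z)\,u$, from the variety of triples $(E,z,E')$ with $(E+z,E')\in Y_6$.

Let $\Gamma$ be the normalization of $W^1_5$. Recall that $G_5$ is a $\bP^1\times\bP^2$-bundle over $W^1_5$. For $\alpha\in H^1(\Gamma,\eta)$, let $j(\alpha)\in H_7(Y_5,\eta)$ be the class it defines on $G_5$. As $u$ is algebraic, $(\beta u)_5$ lies in the lowest weight part of $H_7(Y_5,\eta)$. The localization sequence for $G_5\subset Y_5$ and \eqref{kunneth} then give
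\[
(\beta u)_5=\rho^*\mu+j(\alpha),\qquad\mu\in H^5(C^{(5)},\eta),\quad\alpha\in H^1(\Gamma,\eta).
\]
Pair this with $H\rho^*\mu'$, for $\mu'\in H^5(P)$. The left side gives zero because $w_1(u)=0$. The term $j(\alpha)$ gives zero because $\rho(G_5)$ is a surface. Hence $\mu=0$.

Classes on $\Gamma$ can be represented away from any finite set, so the next two products can be computed over the smooth locus of $W^1_5$. On a fiber $\bP^1\times\bP^2$, the normal bundle of $G_5$ is $\cO(-1)\boxtimes\Omega(1)$, and $c_2\cdot H=2$. Let $e:\Gamma\times C\to T$ be the sum map. Using \eqref{push} for the second formula, we find
\[
\int_{Y_5}j(\alpha)j(\alpha')H=2\int_\Gamma\alpha\alpha',\qquad
\int_{Y_5}(\beta u)_5\,j(\alpha')H=-2\int_{\Gamma\times C}e^*S\cdot\beta\alpha' .
\]
Here $e^*S$ is defined off a finite set, and so is a class in
\[
H^2(\Gamma\times C,\eta)=H^1(\Gamma,\eta)\otimes H^1(C,\eta).
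\]
So $\alpha$ is, up to sign, the image of $\beta$ under the correspondence $e^*S$. If $\alpha_i,\alpha_i'$ correspond to the basis in \eqref{xi}, then $e^*S=\pm\sum(\alpha_i\beta'_i-\alpha'_i\beta_i)$. Hence
\begin{equation}\label{five}
\sum_i\int_{Y_5}(\beta_iu)_5(\beta'_iu)_5H=2\sum_i\int_\Gamma\alpha_i\alpha'_i=-(e^*S)^2 .
\end{equation}

\emph{Step 4: the number $u^2h\xi$.} Cut by a general hyperplane of $|K|$ and remove the finitely many points lying over $\cB$. Since $\beta$ is exact near these points, $\beta u$ lifts to cohomology with compact support. So does $j(\alpha)$. The product of two classes admitting such lifts is independent of the lifts. We may therefore compute $u^2H\beta_i\beta'_i$ by \eqref{orth}, and type $5$ contributes \eqref{five}.

Compute $(e^*S)^2$ with the cycles $S_1,S_2$. Near the preimage of a singular point of $T$, their pullbacks are $m$ times two effective curves without common component. Such a point contributes a nonnegative number. The other points contribute $\zeta\cdot e_*[\Gamma\times C]$, which is $\zeta\cdot(6a-2\theta)$ by \eqref{base}. So \eqref{five} is at most $-\zeta\cdot(6a-2\theta)$. Exchanging $E$ and $E'$, the contribution of type $7$ is at most $-\zeta\cdot(6b-2\theta)$. These two bounds add up to $2s$. By \eqref{xi},
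\[
8\,u^2h\xi\le2^{12}\cdot2s .
\]
Comparison with \eqref{h2} finishes the proof.
\end{proof}

The opposite inequality holds for classes pulled back from $\Xi$. To prove it we need a local normal form.

\begin{lem}\label{normal}
Suppose that $\Sing\Xi$ is finite, and let $M\in Z$. There are local coordinates $(t,x)$, with $t\in\bC^2$ and $x$ a $2\times2$ matrix, in which $\Xi=\{p(t)q(t)=\det x\}$ and $\cF$ is the cokernel of
\[
\begin{pmatrix}pJ&x\\-{}^tx&qJ\end{pmatrix},\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
\end{lem}

\begin{proof}
We first show that the Hessian of $\Xi$ has rank $\ge4$. By Lemma~\ref{sing}(2), this can fail only if $\bP(\ker\mu_M)$ is a line tangent to the Grassmannian and meeting it in a single point. That point is a pencil $\langle s_1,s_2\rangle=f^*|L|+D$, with $L$ base-point-free and $\deg D\in\{0,2\}$.

If $D$ is a pullback, then $M=f^*N$ with $h^0(N)=h^0(N+\eta)=2$. This gives two decomposable elements, which is excluded. So $D$ and $\sigma D$ are disjoint. Tangency gives a nontrivial first-order deformation of the pencil inside $|M|$ preserving $s_1\sigma^*s_2=s_2\sigma^*s_1$. At each point of $\tC$ one of the pairs $(s_i)$, $(\sigma^*s_i)$ is nonzero, so the deformation comes from one of $(L,D)$. But $D-\sigma D\sim M-\sigma^*M$ is constant and $K+\eta$ is very ample. Hence $D$ is constant, and so are $L$ and the pencil. This is a contradiction.

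Thus $\Xi$ has an equation $F(t)=\det x$. By Kn\"orrer periodicity \cite{Kn}, its maximal Cohen--Macaulay modules without free summands come from reduced matrix factorizations of $F$. A factorization of size $r$ gives a module with $4r$ generators. So $\cF$ comes from a factorization $F=pq$, and this yields the stated matrix.
\end{proof}

\begin{prop}\label{upper}
Suppose that $\Sing\Xi$ is finite. If $u\in H_8(X)$ restricts over $\Xi_\sm$ to the pullback of a class $\bar u\in H^4(\Xi_\sm)$, then $u^2h^2\le u^2h\xi$.
\end{prop}

\begin{proof}
Near $M\in Z$ use Lemma~\ref{normal}. Let $p_i$ and $q_j$ be the branches of $p$ and $q$. They are all distinct, since the singularity is isolated. For a nonzero row vector $\lambda$ and a nonzero column vector $\mu$, put
\[
\Pi_i(\mu)=\{p_i=0,\ x\mu=0\},\qquad \Pi'_j(\lambda)=\{q_j=0,\ \lambda x=0\}.
\]
Their boundaries generate $H_5$ of the link. Indeed, the complement of $\{\lambda x=0\}$ is an affine bundle over the product of a ball with $\bC^2\setminus0$, so it has no $H^4$. Moreover $\Pi_i(\mu)+\{p_i=0,\lambda x=0\}$ is the complete intersection $\{p_i=\lambda x\mu=0\}$.

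Represent $\bar u$ by two cycles that have the form $\sum m_i\Pi_i(\mu)+\sum m'_j\Pi'_j(\lambda)$ near each $M\in Z$, for two general choices of $(\lambda,\mu)$. Elsewhere on $\Xi_\sm$ we take them in general position. They meet in a $2$-cycle $\gamma$. Near $M$, it consists of:
\begin{itemize}
\item the branches $\{p_i=0,x=0\}$ and $\{q_j=0,x=0\}$, with multiplicities $m_i^2$ and $m_j'^2$;
\item two lines $\{t=0,\ \lambda x=0,\ x\mu=0\}$, each with multiplicity $\sum m_im'_j\,(p_i\cdot q_j)$.
\end{itemize}
Here $(p_i\cdot q_j)$ is the intersection multiplicity of the two plane branches.

Write the points of $|M|$ as $[y:y']$ with $y,y'\in\bC^2$. The strict preimages of $\Pi_i(\mu)$ and $\Pi'_j(\lambda)$ meet $|M|$ inside the planes $y'\in\bC\mu$ and $y\in\bC\,{}^t\lambda$. So the two lifted cycles have no common surface in $|M|$. Hence $u^2$ is the class of the closure of the $\bP^1$-bundle over $\gamma\setminus Z$.

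It follows that $u^2h\xi=\xi\cdot\gamma$, and that $u^2h^2$ is the degree of $\bigwedge^2\cF$ modulo torsion on the normalization of $\gamma$. Since $\bigwedge^2\cF=I_{Z/\Xi}(\Xi)$ and $I_Z=(x,p,q)$, we obtain
\[
u^2h\xi-u^2h^2=\ord_\gamma I_Z=\sum_{M\in Z}\ \sum_{i,j}(p_i\cdot q_j)(m_i+m'_j)^2\ge0 .\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{prop}\label{finite}
If $P$ has Picard number $1$, then $\Sing\Xi$ is finite.
\end{prop}

\begin{proof}
By Lemma~\ref{sing} it suffices to exclude that $Z$ has components of dimension $1$. Let $W$ be their union, with the reduced structure. All the $\mu_M$ have rank $\ge4$, so $W$ lies locally in a smooth surface and is a local complete intersection. Let $N_W$ be its normal bundle in $P^+$, and put $d=\xi\cdot W$ and $\kappa=\deg N_W$. The spaces $H^0(M)$ form a bundle $V$ of rank $4$ and degree $-d$ on $W$. The map $d\phi:N_W\to\bigwedge^2V^\vee$ is generically injective, and its kernel has dimension $\le1$ at every point.

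Along $Z$, the Schubert variety of Section~\ref{pfaff} is smooth, with normal bundle $\bigwedge^2V^\vee$ over $W$. So $16=\xi^6/45=3d+s_0(Z,P^+)$, where $s_0$ is the degree of the zero-dimensional Segre class. On the blow-up of $W$, the preimage of $Z$ consists of the exceptional divisor and a residual scheme, which is finite by the properties of $d\phi$. The residual formula \cite[Proposition 9.2]{Fu} gives $s_0(Z,P^+)\ge s_0(W,P^+)=-\kappa$. Therefore
\begin{equation}\label{excess}
3d-\kappa\le16 .
\end{equation}

Let $u=[\bP(V)]\in H_8(X)$. By Lemma~\ref{split}, $u=cv+u_6$ with all $w_j(u_6)=0$. Applying $w_3$ gives $c=d/16$ and $[W]=\frac d6\cdot\frac{\xi^5}{5!}$. In particular $6$ divides $d$.

In $X_\sm$, the normal bundle of $\bP(V)$ is the kernel of the surjection $N_W\to(V/\cO(-1))^\vee(1)$. Its second Chern class is $2h^2+(3\xi-2c_1(N_W))h$. So $u^2h\xi=2d$ and $u^2h^2=5d-2\kappa$. By \eqref{wv} we have $v^2h\xi=16$ and $v^2h^2=0$. Using \eqref{excess}, we get
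\[
u_6^2h\xi=2d-d^2/16,\qquad u_6^2h^2=5d-2\kappa\le32-d .
\]
Proposition~\ref{lower} now gives $d\le32$ and $32-d\ge4d-d^2/8$; these also hold if $u_6=0$. The second inequality reads $(d-8)(d-32)\ge0$. Since $6$ divides $d$, we must have $d=6$.

So $W$ has the minimal class. By the criterion of Matsusaka and Hoyt \cite{Ho}, $P$ is a Jacobian or a product of Jacobians. Then $\dim\Sing\Xi\ge2$, contradicting Lemma~\ref{sing}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainB} for $g=7$]
By Lemma~\ref{NS} we may assume that $P$ has Picard number $1$. Then $\Sing\Xi$ is finite by Proposition~\ref{finite}. Let $u\in H_8(X)$ be the unique extension of $\pi^*\bar v'$. It is algebraic and $\sigma$-invariant. Over $\Xi_\sm$, the fiber integrals of $1,h,h^2$ are $0,1,\xi$. As $\bar v'$ has zero direct image in $P^+$, we get $w_0(u)=w_1(u)=w_2(u)=0$.

By Lemma~\ref{split}, $u_6=u-cv$. This class satisfies $w_1(u_6)=0$, and over $\Xi_\sm$ it is the pullback of $\bar v'-c\bar v$. If it were nonzero, Propositions~\ref{lower} and~\ref{upper} would give
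\[
0<u_6^2h^2\le u_6^2h\xi\le\tfrac12\,u_6^2h^2 .
\]
So $\bar v'=c\bar v$, and Theorem~\ref{criterion} applies.
\end{proof}

\section{The degree on divisors}\label{div}

\begin{proof}[Proof of Theorem~\ref{mainA}]
We use the following facts from the proof of \cite[Theorem 7.1]{LNR}. For $g\ge8$, the curves of Clifford index $\le2$ have codimension $\ge2$ in moduli. For $g=7$ they form the tetragonal divisor, which differs from the divisor of curves with a semicanonical pencil. So the general point of each divisor in the statement has Clifford index $\ge3$, and Theorem~\ref{mainB} applies.
\end{proof}

\begin{rem}\label{IL}
Izadi and Lange \cite{IL} apply the tetragonal construction to a simply ramified map $r:C\to Y$ of degree $4$, where $Y$ may have positive genus. They obtain a curve of liftings $r_1:\tC_1\to Y$ of degree $8$, and isogenies $s:P_1\to P$ and $s^t:P\to P_1$ with $s^ts=4$. From $s^*\xi=4\xi_1$ they infer that $s$ kills the $2$-torsion (Proposition 3.3 of the arXiv version), so that $s/2$ is an isomorphism. Then $s^t$ would kill the $2$-torsion too.

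This fails when $g(Y)>0$. Each lifting of the fiber through $x\in C$ contains exactly one of the two points over $x$. Hence $s^t(f^*\varepsilon)=r_1^*\Nm_r\varepsilon$, and the $2$-torsion points of $P$ are the $f^*\varepsilon$ with $\varepsilon\in\langle\eta\rangle^\perp$. Suppose that $r$ is ramified and the monodromy is the whole Weyl group $W(D_4)$. Then neither $r$ nor $r_1$ factors through a nontrivial \'etale cover of $Y$. So $r_1^*$ is injective and $\Nm_r$ is surjective on $2$-torsion points. As $\langle\eta\rangle^\perp$ has index $2$, some $s^t(f^*\varepsilon)$ is nonzero. Thus $s$ is not divisible by $2$, and the construction provides only an isogeny.
\end{rem}

\end{document}
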